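\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,theorem}

\theoremstyle{change}
{\theorembodyfont{\slshape}
\newtheorem{thm}{Theorem.}[subsection]
\newtheorem{cor}[thm]{Corollary.}
\newtheorem{lem}[thm]{Lemma.}
\newtheorem{prop}[thm]{Proposition.}}
{\theorembodyfont{\rmfamily}
\newtheorem{defn}[thm]{Definition.}}
\newenvironment{proof}{\noindent{\bf Proof:\ }}{\hspace*{\fill}$\Box$\par\medskip}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{0pt}{-3ex plus -1ex}{-1em}{\bfseries}}
\makeatother
\numberwithin{equation}{subsection}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\End}{End}
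\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ad}{ad}

\title{On the endomorphism algebras of motives over $\QQ$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every finite dimensional division algebra with a positive involution, equipped with any Galois action which respects the involution, is the geometric endomorphism algebra of a motive over $\QQ$. The motives are cut out of the second cohomology of surfaces. As an application, we determine the number fields which are generated by the Frobenius traces of a pure, Lie irreducible compatible system of representations of $\Gal(\bar\QQ/\QQ)$: they are exactly the totally real fields and the CM fields.
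\end{abstract}

\tableofcontents

\section*{Introduction}

The endomorphism algebra of a simple abelian variety is a finite dimensional division algebra $D$ over $\QQ$. A polarization defines an involution $a\mapsto a^*$ of $D$ which is {\it positive}, meaning that
$$\Tr_{D/\QQ}(aa^*)>0\quad\text{for all } a\neq 0.$$
Division algebras admitting such an involution are called {\it Albert algebras}. Their centers are the totally real fields and the CM fields, see \cite{Mumford}, \S21. Albert \cite{Albert} proved that each of them belongs to some complex abelian variety, see also Shimura \cite{Shimura}. Non-archimedean constructions were given by Gerritzen \cite{Gerritzen} and by Oort and van der Put \cite{OvdP}. Specialization yields examples over number fields, but the number field then depends on $D$.

The same algebras appear in every weight. Let $k\subseteq\CC$ be a number field and let $G_k=\Gal(\bar k/k)$. By a {\it Galois Albert algebra over $k$} we mean an Albert algebra on which $G_k$ acts continuously, through a finite group of automorphisms which commute with some positive involution. If $M$ is a motive for absolute Hodge cycles over $k$ which stays simple over $\bar k$, then $\End(M_{\bar k})$ is a Galois Albert algebra, because $M$ has a polarization over $k$, see \cite{DMOS}, II.6. The inverse problem asks which algebras occur when $k$ is {\it fixed}, above all for $k=\QQ$. For a field with trivial Galois action, this is the question of which number fields are coefficient fields of absolutely simple motives over $\QQ$.

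Weil restriction moves any example down to $\QQ$, but it destroys absolute simplicity. The explicit families of Jacobians of Mestre \cite{Mestre}, of Tautz, Top and Verberkmoes \cite{TTV} and of Ellenberg \cite{Ellenberg} have multiplication by subfields of cyclotomic fields. The traces of Artin representations and of Katz's quasi-unipotent rigid local systems \cite{Katz96} are cyclotomic as well. Modular forms do provide non-abelian coefficient fields, cf.~\cite{Ribet}, but no way of prescribing them is known. A local system of geometric origin on a punctured line whose adjoint trace field is a non-abelian cubic field was obtained from a Shimura curve by Fres\'an, Lam and Qin \cite{FLQ}. As far as we know, the inverse problem over $\QQ$ was open even for totally real fields. In this article we solve it for all Galois Albert algebras.

\medskip
The argument has a topological and an arithmetic part. In Section~\ref{sec1} we take a local system on an affine curve, push it forward to the affine line, and apply the middle convolution. We show the following:
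\begin{itemize}
\item The direct image under a function with simple branching keeps the complex constituents irreducible and distinct, see Prop.~\ref{direct}.
\item The monodromy of the convolution is dense in a special unitary group over the endomorphism algebra of the original system, see Thm.~\ref{monodromy}.
\end{itemize}
This way of forming local systems is due to Katz, who used it to determine the monodromy of families of twists of a single irreducible sheaf, see \cite{Katz02}, Chap.~5. We follow his method, but we have to treat all conjugate constituents together. What matters for us is that the base curve, whose genus we cannot control, is replaced by the line, while neither the endomorphism algebra nor the field of definition changes.

Section~\ref{sec2} contains the arithmetic part:
\begin{itemize}
\item Adapting the construction of \cite{Gerritzen} and \cite{OvdP}, we find an abelian scheme with given Galois Albert algebra over a curve which is geometrically connected over $k$, see Prop.~\ref{curve}.
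\item We show that almost all rational fibres of the convolution have large Galois image and come from motives, see Prop.~\ref{special} and Prop.~\ref{motive}.
\end{itemize}

The motives are of a concrete kind. A {\it surface motive} over $k$ is a pair $M=(Z,\pi)$, where $Z$ is a smooth projective surface over $k$ and $\pi$ is an algebraic cycle on $Z\times Z$ with rational coefficients, defined over $k$, which acts on cohomology as a projector onto a subspace $M_B\subseteq H^2(Z(\CC),\QQ)$. Its $\ell$-adic realization is the $G_k$-module $M_\ell=M_B\otimes\QQ_\ell$. We write $\End(M_{\bar k})$ for the algebra of endomorphisms of $M_B$ induced by algebraic cycles over $\bar k$. Our main result is as follows (see Thm.~\ref{main}):

\medskip
\noindent{\bf Theorem I.} {\it Let $k$ be a number field and let $D$ be a Galois Albert algebra over $k$. Then there are surface motives $M$ over $k$, of arbitrarily large rank, with a $G_k$-equivariant isomorphism $\End(M_{\bar k})\simeq D$. All absolute Hodge endomorphisms of $M_{\bar k}$ lie in $D$.}

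\medskip
In particular, every Albert algebra is the endomorphism algebra of an absolutely simple motive over $\QQ$ whose endomorphisms are all defined over $\QQ$. Our motives have weight two. The corresponding problem in weight one, that is, for abelian varieties over $\QQ$, is not settled here.

A Galois representation is {\it Lie irreducible} if its restriction to every open subgroup is irreducible. The second result concerns such representations (see Thm.~\ref{traces}):

\medskip
\noindent{\bf Theorem II.} {\it A number field is the trace field of a pure compatible system of Lie irreducible representations of $G_\QQ$ if and only if it is totally real or a CM field. The system can be chosen to occur in the cohomology of a smooth projective variety over $\QQ$.}

\medskip
We also show that every division algebra of finite dimension over $\QQ_\ell$ is the commutant of a Lie irreducible representation of $G_\QQ$ coming from geometry (Cor.~\ref{schur}).

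\section{Convolution of direct images}\label{sec1}

In this section, curves are smooth complex algebraic curves with the analytic topology.

\subsection{Some notation.}\label{notation}
Let $D$ be an Albert algebra with positive involution $*$ and center $E$, and let $[D:E]=d^2$. The involution induces complex conjugation on $E$. The algebra $D\otimes\CC$ is a product of matrix algebras of size $d$, indexed by the embeddings $\sigma:E\to\CC$. We fix a primitive idempotent $\epsilon_\sigma$ in each factor. For a left $D$-module $V$ of finite rank, or a local system of such modules, we put $V_\sigma=\epsilon_\sigma(V\otimes\CC)$. Then
$$V\otimes\CC\simeq\bigoplus_\sigma V_\sigma^{\oplus d},$$
and the dimension of $V_\sigma$ does not depend on $\sigma$. A $\QQ$-bilinear form $\psi$ on $V$ is {\it compatible} if $\psi(av,v')=\psi(v,a^*v')$ for all $a\in D$. A nondegenerate compatible form identifies $V_{\bar\sigma}$ with the dual of $V_\sigma$.

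Let $\psi$ be nondegenerate, compatible and symmetric. We denote by $\SU_D(V,\psi)$ the algebraic group over $\QQ$ of $D$-linear isometries of reduced norm one. If $\Phi$ is a set of representatives of the embeddings modulo complex conjugation, then
\begin{equation}\label{su}
\SU_D(V,\psi)_\CC=\prod_{\sigma\in\Phi}G_\sigma .
\end{equation}
Here $G_\sigma=\SL(V_\sigma)$ if $E$ is a CM field, $G_\sigma=\Sp(V_\sigma)$ if $D$ is a totally definite quaternion algebra, and $G_\sigma=\SO(V_\sigma)$ otherwise.

\begin{defn}\label{type}
Let $C$ be a connected affine curve. A local system $\cH$ of left $D$-modules on $C$, equipped with a nondegenerate compatible alternating form, is {\it of type $D$} if the following conditions hold:
\begin{enumerate}
\item The monodromy representation of $\cH$ is semisimple.
\item The commutant of every subgroup of finite index of $\pi_1(C)$ is $D$.
\item The rank $r$ of the systems $\cH_\sigma$ is at least $2$.
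\end{enumerate}
\end{defn}

By the first two conditions, the $\cH_\sigma$ are irreducible and pairwise non-isomorphic on every connected finite unramified cover of $C$.

\subsection{Convolution with the quadratic Kummer sheaf.}
If $j:C\to\bar C$ is the smooth completion of a curve, then the {\it parabolic cohomology} of a local system $\cH$ on $C$ is $H^1_p(C,\cH)=H^1(\bar C,j_*\cH)$. It does not change when points are removed from $C$.

Let $U=\Aff^1\setminus\{u_1,\dots,u_b\}$. For $t\in U$, let $\cL_t$ be the $\QQ$-local system of rank one on $\Aff^1\setminus\{t\}$ defined by $\sqrt{t-x}$. The {\it middle convolution} of a local system $\cW$ on $U$ is the local system $\MC(\cW)$ on $U$ with stalks
$$\MC(\cW)_t=H^1_p(U\setminus\{t\},\cW\otimes\cL_t).$$
The functor $\MC$ is $\QQ$-linear and commutes with extension of scalars. We need the following results of Katz \cite{Katz96}, Chap.~5 and 6. For the topological setting see \cite{DR}, and see \cite{Dettweiler}, Prop.~1.4.1, Cor.~1.6.4 and Lemma~1.8.1, for the rank, the irreducibility and the local monodromy.

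\begin{prop}\label{mc}
Let $\cW$ be an irreducible complex local system on $U$ with local monodromies $A_1,\dots,A_b,A_\infty$. Assume that at least two of $A_1,\dots,A_b$ are nontrivial.
\begin{enumerate}
\item The system $\MC(\cW)$ is irreducible, and $\MC(\MC(\cW))\simeq\cW$.
\item Its rank is $\sum_{j=1}^b\rk(A_j-1)-\dim\ker(A_\infty+1)$.
\item If $A_j^2=1$, then the local monodromy of $\MC(\cW)$ at $u_j$ is $1+n_j$, where $n_j^2=0$ and $\rk(n_j)=\rk(A_j-1)$.
\end{enumerate}
\end{prop}

\subsection{Direct images under Morse functions.}
A {\it Morse function} on a connected affine curve $C$ is a finite morphism $f:C\to\Aff^1$ whose critical points are nondegenerate and have distinct images.

\begin{lem}\label{morse}
If $C$ is defined over a subfield $k\subseteq\CC$, then it has Morse functions of arbitrarily large degree which are defined over $k$.
\end{lem}

\begin{proof}
Let $\Sigma=\bar C\setminus C$. For large $m$, the space $H^0(\bar C,\mathcal O(m\Sigma))$ maps onto the functions on any subscheme of length four of $C$, and its general element has a pole of order $m$ at each point of $\Sigma$. A degenerate critical point at a given point imposes two linear conditions. Two given critical points with the same value impose three. As the points move in families of dimension one and two respectively, the Morse functions of degree $m|\Sigma|$ contain a dense Zariski open subset of this space. Such a subset has $k$-rational points.
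\end{proof}

Let $\cH$ be of type $D$ on $C$, and let $f$ be a Morse function of degree $\nu$ with critical values $u_1,\dots,u_b$. Let $U$ be the complement of the critical values and put $\cW=f_*\cH|_U$.

\begin{prop}\label{direct}
Assume that $\nu\geq3$. Then the systems $\cW_\sigma$ are irreducible and pairwise non-isomorphic. Their local monodromies at the $u_j$ satisfy $A_j^2=1$ and $\rk(A_j-1)=r$.
\end{prop}

\begin{proof}
The group $\Gamma=\pi_1(U,x_0)$ is generated by simple loops $\gamma_j$ around the $u_j$. Let $c_1,\dots,c_\nu$ be the points over $x_0$ and let $H_{\sigma,i}$ be the stalk of $\cH_\sigma$ at $c_i$. The stalk of $\cW_\sigma$ is $W_\sigma=\bigoplus_iH_{\sigma,i}$. Since $\cH$ is a local system on all of $C$, the loop $\gamma_j$ acts as an involution which exchanges two summands and is the identity on the others. This proves the last assertion.

The group $\Gamma$ acts on the $c_i$ through a transitive group generated by transpositions, hence through $S_\nu$. Let $\Gamma_0$ be the kernel. Its image in $\pi_1(C,c_i)$ has finite index. So the $\Gamma_0$-modules $H_{\sigma,i}$ are irreducible, and they are pairwise non-isomorphic for fixed $i$.

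Suppose that $H_{\sigma,i}\simeq H_{\tau,i'}$ for some $i\neq i'$. Conjugating by $\Gamma$, we obtain the same for all pairs $i\neq i'$. Since $\nu\geq 3$, the modules $H_{\sigma,1},\dots,H_{\sigma,\nu}$ are then all isomorphic. Let $R$ be the image of $\CC[\Gamma_0]$ in $\End(W_\sigma)$. It is normalized by $\Gamma$, and each restriction map $R\to\End(H_{\sigma,i})$ is an isomorphism. Every $\gamma_j$ is the identity on at least one summand, so it centralizes $R$. Hence $\Gamma$ centralizes $R$, and $R$ is commutative. This contradicts $r\geq2$.

Thus all the $H_{\sigma,i}$ are pairwise non-isomorphic. Since $\Gamma$ permutes the summands of $W_\sigma$ transitively, the first assertion follows.
\end{proof}

\subsection{Nilpotent elements of small rank.}
The next lemma is a variant of a theorem of Zarhin \cite{Zarhin}. The case we need has a short proof.

\begin{lem}\label{lie}
Let $\fg\subseteq\mathfrak{sl}(V)$ be a complex semisimple Lie algebra which acts irreducibly and is generated by elements $n$ with $n^2=0$ and $\rk(n)\leq r$. Assume that $\dim V>288r^2$. Then $\fg$ is $\mathfrak{sl}(V)$, $\mathfrak{so}(V)$ or $\mathfrak{sp}(V)$. Moreover, every irreducible $\fg$-module of dimension $\dim V$ is isomorphic to $V$ or to its dual.
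\end{lem}

\begin{proof}
Suppose that $\fg=\fg'\times\fg''$ with nonzero factors. Then $V=V'\otimes V''$, and each generator has the form $n=n'\otimes1+1\otimes n''$ with $n'$ and $n''$ nilpotent. Taking partial traces of the equation $n^2=0$ gives $n'^2=0$ and $n''^2=0$, and therefore $n'\otimes n''=0$. So each generator lies in one of the two factors, and both factors contain a nonzero generator. It follows that $\dim V''\leq r$ and $\dim V'\leq r$, which is impossible. Hence $\fg$ is simple. Let $l$ be its rank.

The closure of a nonzero nilpotent orbit contains the long root vectors, see \cite{CM}, Thm.~4.3.3. So a long root vector has square zero and rank at most $r$, and the corresponding coroot $h$ satisfies $\Tr(h^2)\leq2r$. The squared lengths of two coroots differ by a factor of at most $3$. Thus $\Tr(h_\alpha^2)\leq 6r$ for every root $\alpha$, and $h_\alpha$ has at most $6r$ nonzero eigenvalues. By the representation theory of $\mathfrak{sl}_2$, every root vector $e_\alpha$ has rank at most $6r$. The $e_{\pm\alpha}$ with $\alpha$ simple generate $\fg$, so $V=\fg V$ is the sum of their images. We obtain
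$$\dim V\leq12rl,$$
and hence $l>24r$. In particular $\fg$ is classical, of rank greater than $24$. For such an algebra, every nontrivial irreducible module other than the standard module and its dual has dimension at least $l(l+1)/2$. This number exceeds $12rl$, which proves both claims.
\end{proof}

\subsection{The monodromy of the convolution.}\label{convolution}
We put $\cV=\MC(\cW)$. It is a local system of $D$-modules on $U$ with $\cV_\sigma=\MC(\cW_\sigma)$. Since $f$ is finite, its stalks are
\begin{equation}\label{stalk}
V_t=H^1_p\bigl(C\setminus f^{-1}(t),\,\cH\otimes f^*\cL_t\bigr).
\end{equation}
The alternating form on $\cH$ and the cup product define a compatible symmetric form $\psi$ on $\cV$. It is nondegenerate by Poincar\'e duality.

\begin{thm}\label{monodromy}
Let $\cH$ be of type $D$ and let $f$ be a Morse function of degree $\nu>288r+2$. Then the rank $N$ of the systems $\cV_\sigma$ is at least $(\nu-2)r$. The monodromy group of $\cV$ is Zariski dense in $\SU_D(V_t,\psi)$. This group is connected and semisimple, its commutant in $\End(V_t)$ is $D$, and it fixes no line in $V_t\otimes\CC$.
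\end{thm}

\begin{proof}
Let $g$ be the genus of $\bar C$ and let $s=|\bar C\setminus C|$. The Hurwitz formula gives $b=2g-2+\nu+s$. The monodromy $A_\infty$ of $\cW_\sigma$ permutes the $\nu$ summands of the stalk in $s$ cycles, and an eigenvector is determined by one component in each cycle. So $\dim\ker(A_\infty+1)\leq sr$. By Prop.~\ref{mc} and Prop.~\ref{direct},
$$N\geq(b-s)r\geq(\nu-2)r>288r^2 .$$
The same propositions show that the $\cV_\sigma$ are irreducible and pairwise non-isomorphic, and that each $\gamma_j$ acts on $V_{t,\sigma}$ as $1+n_j$ with $n_j^2=0$ and $\rk(n_j)=r$.

Let $G$ be the Zariski closure of the monodromy group. It acts semisimply and is generated, as an algebraic group, by unipotent elements. So it is connected, semisimple and contained in $\SU_D(V_t,\psi)$. Its commutant is $D$ and it fixes no line. Let $\fg$ be its complex Lie algebra and let $\fg_\sigma$ be the image of $\fg$ in $\End(V_{t,\sigma})$. The algebra $\fg_\sigma$ is generated by the $n_j$, so Lemma~\ref{lie} applies to it. If $E$ is totally real, then $V_{t,\sigma}$ carries an invariant form which is unique up to a scalar. If $E$ is a CM field, then $V_{t,\sigma}$ is not isomorphic to its dual $V_{t,\bar\sigma}$. In both cases $\fg_\sigma$ is the Lie algebra of the group $G_\sigma$ in \eqref{su}, and it is simple.

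Suppose that the maps $\fg\to\fg_\sigma$ and $\fg\to\fg_\tau$ have the same kernel. By the last part of Lemma~\ref{lie}, the $\fg$-module $V_{t,\tau}$ is isomorphic to $V_{t,\sigma}$ or $V_{t,\bar\sigma}$. As $G$ is connected, this is an isomorphism of monodromy representations. So $\tau=\sigma$ or $\tau=\bar\sigma$. The $\fg_\sigma$ with $\sigma\in\Phi$ are therefore distinct simple factors of $\fg$, and $G=\SU_D(V_t,\psi)$.
\end{proof}

\section{Families of motives with given endomorphisms}\label{sec2}

Let $k\subseteq\CC$ be a number field and let $D$ be a Galois Albert algebra over $k$. We fix a finite Galois extension $L/k$ such that $G_k$ acts through $\Delta=\Gal(L/k)$, and a positive involution $*$ which commutes with $\Delta$. For an abelian variety $A$ we write $\End^0(A)=\End(A)\otimes\QQ$.

\subsection{Totally degenerate abelian varieties.}\label{tori}
We recall the uniformization theorem for split analytic tori, see \cite{FvdP}, Chap.~6, or \cite{FC}, Chap.~III. Let $K'$ be a complete field with discrete valuation $v$ and residue characteristic zero. Let $Y$ be a lattice and let $q:Y\times Y\to K'^\times$ be a symmetric bilinear map such that $v\circ q$ is positive definite. Then the quotient of the torus $\Hom(Y,\mathbb G_m)$ by the points $q(y,\cdot)$ is a polarized abelian variety $A_q$ over $K'$, which depends functorially on $(Y,q)$. It has the following properties:
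\begin{itemize}
\item The geometric endomorphisms of $A_q$ correspond to the $\alpha\in\End(Y)$ for which there is an $\alpha'\in\End(Y)$ with $q(\alpha y,y')=q(y,\alpha'y')$. The Rosati involution sends $\alpha$ to $\alpha'$.
\item There is an exact sequence of Galois modules
\begin{equation}\label{tate}
0\longrightarrow\Hom(Y,\QQ_\ell(1))\longrightarrow V_\ell(A_q)\longrightarrow Y\otimes\QQ_\ell\longrightarrow0 .
\end{equation}
The inertia group acts unipotently. The kernel and the image of its logarithm are both equal to $\Hom(Y,\QQ_\ell(1))$.
\end{itemize}
The idea of prescribing endomorphisms through multiplicatively independent periods comes from \cite{Gerritzen} and \cite{OvdP}. Galois actions on such degenerations are studied by Lan and Suh \cite{LS}.

\begin{prop}\label{local}
There is a polarized abelian variety $A$ of dimension $2[D:\QQ]$ over $K=k((z))$ which becomes isomorphic to some $A_q$ over $KL$ and satisfies $\End^0(A_{\bar K})=D$. The Rosati involution is $*$, and $G_K$ acts on $D$ through the given action of $\Delta$.
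\end{prop}

\begin{proof}
Choose an order $\mathcal O\subseteq D$ which is stable under $\Delta$ and $*$, and let $Y=\mathcal O^2$. The form
$$\beta_0(y,y')=\Tr_{D/\QQ}\bigl(y_1(y_1')^*+y_2(y_2')^*\bigr)$$
is integral, symmetric, positive definite, compatible and invariant under $\Delta$. Let $\beta_1,\dots,\beta_m$ be integral forms which span the space of all compatible symmetric forms on $D^2$. Choose $\theta_1,\dots,\theta_m\in L^\times$ such that the $m|\Delta|$ elements $\delta(\theta_i)$ are distinct. We define
$$q(y,y')=z^{\beta_0(y,y')}\prod_{i=1}^m\prod_{\delta\in\Delta}\bigl(1-\delta(\theta_i)z\bigr)^{\beta_i(\delta^{-1}y,\,\delta^{-1}y')}\ \in\ L((z))^\times .$$
Then $v\circ q=\beta_0$ and $\delta(q(y,y'))=q(\delta y,\delta y')$. The action of $\Delta$ on $Y$ thus gives a descent datum on the polarized variety $A_q$. Let $A$ be the resulting variety over $K$.

Left multiplication by $a\in\mathcal O$ is an endomorphism with adjoint $a^*$, and $\delta$ conjugates it to $\delta(a)$. Conversely, let $\alpha$ be a geometric endomorphism. The elements $z$ and $1-\delta(\theta_i)z$ are multiplicatively independent, so
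$$\beta_i(\alpha y,y')=\beta_i(y,\alpha'y')\quad\text{for } i=0,\dots,m.$$
The compatible symmetric forms are the forms $\beta_0(sy,y')$, where $s$ is $D$-linear and self-adjoint for $\beta_0$. Hence $\alpha$ commutes with all these $s$. Among them are the two coordinate projections and the maps
$$(y_1,y_2)\longmapsto(y_2c^*,\,y_1c),\qquad c\in D.$$
It follows that $\alpha(y_1,y_2)=(\alpha_1y_1,\alpha_2y_2)$ with $\alpha_2(yc)=\alpha_1(y)c$ for all $y,c\in D$. So $\alpha_1=\alpha_2$ is left multiplication by an element of $D$.
\end{proof}

\subsection{Descent to a curve.}
The next step uses that $k$ is algebraically closed in $k((z))$.

\begin{prop}\label{curve}
There are a smooth, affine, geometrically connected curve $C$ over $k$ and a polarized abelian scheme $\mathcal A\to C$ with a $G_k$-equivariant embedding $D\subseteq\End^0(\mathcal A_{\bar k})$, such that the first rational homology of the fibres is a local system of type $D$ on $C(\CC)$, with $r=4d$.
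\end{prop}

\begin{proof}
The polarized variety $A$ of Prop.~\ref{local} has a model over a subfield $F\subseteq K$ which is finitely generated over $k$. After enlarging $F$ inside $K$, all its endomorphisms are defined over $FL$. The extension $F/k$ is regular, so $\Gal(FL/F)=\Delta$, and this group acts on $D$ in the given way.

Let $\Pi=\Gal(\bar F/F\bar k)$. Let $\Pi^0\subseteq\Pi$ be the preimage of the identity component of the Zariski closure of the image of $\Pi$ in ${\rm GL}(V_\ell(A))$. It has finite index in $\Pi$ and is normal in $G_F$. Let $R$ be the commutant of $\Pi^0$. We claim that $R=D\otimes\QQ_\ell$. The inclusion $D\otimes\QQ_\ell\subseteq R$ is clear.

By the theorem of Faltings for finitely generated fields (\cite{FW}, Chap.~VI), the $G_F$-module $V_\ell(A)$ is semisimple, and the commutant of any open subgroup of $G_F$ lies in $\End(A_{\bar F})\otimes\QQ_\ell=D\otimes\QQ_\ell$. So the normal subgroup $\Pi^0$ acts semisimply, and $R$ is a semisimple algebra on which $G_F$ acts by conjugation. It suffices to show that an open subgroup of $G_F$ acts trivially on $R$.

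The inertia group of $K$ maps to $\Pi^0$, because it fixes $\bar k$ and acts unipotently. Hence $R$ commutes with its logarithm $n$ and preserves $V_0=\ker(n)={\rm im}(n)$. If $\varphi\in R$ vanishes on $V_0$, then $n\varphi=\varphi n=0$, so the image of $\varphi$ lies in $V_0$. The kernel of the restriction $R\to\End(V_0)$ is therefore an ideal of square zero, and so it vanishes. By \eqref{tate}, the group $G_{KL}$ acts on $V_0$ by scalars. Thus it acts trivially on $R$. The kernel of the action of $G_F$ on $R$ is closed, contains $\Pi^0$, and has open image in $G_F/\Pi=G_k$. Hence it is open, which proves the claim.

Now extend $A$ and its polarization to an abelian scheme over a smooth affine $k$-variety $S$ with function field $F$. The variety $S$ is geometrically connected, and the endomorphisms extend over $S_L$. By the claim and the comparison of \'etale and singular homology, the first homology of the fibres satisfies the first two conditions of Def.~\ref{type} on $S(\CC)$. Its monodromy is infinite, so $\dim S\geq1$. Let $C$ be the intersection of $S$ with a general linear subspace of codimension $\dim S-1$ defined over $k$. By the Lefschetz theorem for quasi-projective varieties (\cite{GM}, Part~II, 5.1), the curve $C(\CC)$ is smooth and connected, and $\pi_1(C(\CC))\to\pi_1(S(\CC))$ is surjective. The polarization gives the compatible alternating form. The local system has rank $4[D:\QQ]$, so $r=4d$.
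\end{proof}

\subsection{Specialization of the convolution.}\label{setup}
Let $\cH$ be the local system of Prop.~\ref{curve}. Using the polarization, we view it as the first cohomology of the fibres. By Lemma~\ref{morse} we can choose a Morse function $f$ over $k$ of degree $\nu>288r+2$. Let $U$, $\cV$ and $\psi$ be as in Section~\ref{convolution}.

The scheme $\mathcal A$, the map $f$ and the double cover $w^2=t-x$ are defined over $k$. The same construction in \'etale cohomology therefore gives a lisse $\QQ_\ell$-sheaf on the $k$-curve $U$, whose analytification is $\cV\otimes\QQ_\ell$, see \cite{Dettweiler}, Prop.~2.3.1 and Prop.~2.3.3. Its stalk at $t\in U(k)$ is the $\ell$-adic version of \eqref{stalk}, with the natural action of $G_k$.

\begin{defn}
A point $t\in U(k)$ is {\it $\ell$-generic} if the image of $G_k$ in ${\rm GL}(V_t\otimes\QQ_\ell)$ contains an open subgroup of $\SU_D(V_t,\psi)(\QQ_\ell)$.
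\end{defn}

In this case the image of every open subgroup of $G_k$ also contains such a subgroup, and the latter is Zariski dense in $\SU_D(V_t,\psi)$.

\begin{prop}\label{special}
For every prime $\ell$, all but finitely many $t\in U(k)$ are $\ell$-generic.
\end{prop}

\begin{proof}
By Thm.~\ref{monodromy}, the image of $\pi_1(U_{\bar k})$ is a compact Zariski dense subgroup of the $\QQ_\ell$-points of a connected semisimple group. It is therefore open, and its Lie algebra is perfect. For an $\ell$-adic representation of the fundamental group of a curve over a number field whose geometric image has a perfect Lie algebra, Cadoret and Tamagawa proved that the Galois image at $t\in U(k)$ is open in the image of $\pi_1(U)$ for all but finitely many $t$, see \cite{CT}, Thm.~1.1. This gives the claim.
\end{proof}

\subsection{Motivic interpretation of the fibres.}
We now realize the generic fibres in the cohomology of surfaces.

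\begin{prop}\label{motive}
Let $t\in U(k)$ be $\ell_0$-generic for some prime $\ell_0$. Then there is a surface motive $M$ over $k$ with $M_B\simeq V_t$, such that $M_\ell\simeq V_t\otimes\QQ_\ell$ is $G_k$-equivariant for every $\ell$. The action of $D$ on $V_t$ defines a $G_k$-equivariant embedding $D\subseteq\End(M_{\bar k})$.
\end{prop}

\begin{proof}
Over the infinite field $k(C)$, the generic fibre of $\mathcal A$ is an isogeny factor of the Jacobian of a smooth projective geometrically connected curve $X$, see \cite{Milne}, Thm.~10.1. Choose a dense open subset $C^\circ\subseteq C\setminus f^{-1}(t)$ over which $X$ extends to a smooth projective family. Let $C'\to C^\circ$ be the \'etale double cover $w^2=t-f$, with involution $\iota$. It is geometrically connected, since $t-f$ has simple zeros. Let $\phi:Z^\circ\to C'$ be the pullback of the family, and let $Z$ be a smooth projective compactification of $Z^\circ$ over $k$.

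Let $T$ be the quotient of $H^2(Z(\CC),\QQ)$ by the span of the divisor classes. It is isomorphic to the orthogonal complement of this span, and the projector onto that complement is given by an algebraic cycle over $k$, see \cite{KMP}. The restriction from $H^2(Z)$ to $H^2(Z^\circ)$ has as its image the part of weight two, and its kernel is spanned by divisor classes. Since $C'$ is affine, the Leray spectral sequence gives an exact sequence
$$0\longrightarrow H^1(C',R^1\phi_*\QQ)\longrightarrow H^2(Z^\circ,\QQ)\longrightarrow\QQ(-1)\longrightarrow0 .$$
The class of a multisection generates the term on the right. The part of weight two of the term on the left is $P=H^1_p(C',R^1\phi_*\QQ)$, see \cite{Zucker}. Hence $T=P/P_0$, where $P_0$ is the space of rational divisor classes in $P$. All maps used here also exist in \'etale cohomology, where they are $G_k$-equivariant.

The pullback of $\cH$ to $C'$ is the image of an idempotent $e$ of $R^1\phi_*\QQ$. We let $D$ act by zero on the kernel of $e$. The idempotent $e$ and the elements of $D$ come from endomorphisms of the Jacobian of $X$ up to isogeny. After shrinking $C^\circ$, they are thus induced by rational combinations of relative correspondences on $Z^\circ$ which are finite over both factors. The one for $e$ is defined over $k$, and the others are defined over $L$. They commute with the lift of $\iota$ to $Z^\circ$. Such a correspondence is proper over $Z^\circ$, so the action of its closure in $Z\times Z$ is compatible with restriction to $Z^\circ$. It follows that $e$, $\iota$ and $D$ act on $T$ through algebraic cycles.

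The idempotent $\varepsilon=e(1-\iota)/2$ of $T$ now defines a surface motive $M$ over $k$ with $M_B=\varepsilon P/\varepsilon P_0$. By \eqref{stalk} we have $\varepsilon P=V_t$. An open subgroup of $G_k$ acts on $P_0\otimes\QQ_{\ell_0}$ by scalars. As $t$ is $\ell_0$-generic and $\SU_D(V_t,\psi)$ fixes no line, we get $\varepsilon P_0=0$. So $M_B=V_t$. The embedding of $D$ is equivariant because its embedding into $\End^0(\mathcal A_{\bar k})$ is.
\end{proof}

\section{Applications to inverse problems}\label{sec3}

\subsection{Albert algebras as endomorphism algebras.}
The following result contains Theorem~I.

\begin{thm}\label{main}
Let $D$ be a Galois Albert algebra over a number field $k$, and let $\Omega$ be a nonempty finite set of primes. Then there are surface motives $M$ over $k$, of arbitrarily large rank, with the following properties:
\begin{enumerate}
\item There is a $G_k$-equivariant isomorphism $\End(M_{\bar k})\simeq D$, and every absolute Hodge endomorphism of $M_{\bar k}$ lies in $D$.
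\item There is a nondegenerate compatible symmetric form $\psi$ on $M_B$ such that, for each $\ell\in\Omega$, the image of $G_k$ on $M_\ell$ contains an open subgroup of $\SU_D(M_B,\psi)(\QQ_\ell)$.
\end{enumerate}
\end{thm}

\begin{proof}
We use the data of Section~\ref{setup}. The rank of $\cV$ tends to infinity with $\nu$. Since $U$ is open in the affine line, $U(k)$ is infinite. By Prop.~\ref{special} it contains a point $t$ which is $\ell$-generic for all $\ell\in\Omega$. The motive $M$ of Prop.~\ref{motive} has the second property, and $D\subseteq\End(M_{\bar k})$.

An algebraic or absolute Hodge endomorphism of $M_{\bar k}$ commutes with an open subgroup of $G_k$, see \cite{DMOS}, I, Prop.~2.9, for the latter case. By the second property it commutes with $\SU_D(M_B,\psi)$. By Thm.~\ref{monodromy} it lies in $D$.
\end{proof}

\begin{cor}\label{schur}
Let $\Lambda$ be a division algebra of finite dimension over $\QQ_\ell$. Then there is a representation of $G_\QQ$ over $\QQ_\ell$, which is a direct summand of the second cohomology of a smooth projective surface over $\QQ$, and whose restriction to every open subgroup is irreducible with commutant $\Lambda$.
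\end{cor}

\begin{proof}
By weak approximation and Krasner's lemma, there is a totally real field $E_0$ such that $E_0\otimes\QQ_\ell$ is the center of $\Lambda$. Let $E$ be the compositum of $E_0$ with an imaginary quadratic field in which $\ell$ splits. It has two places $\lambda$ and $\bar\lambda$ above $\ell$. Let $D$ be the central division algebra over $E$ whose invariant is that of $\Lambda$ at $\lambda$, the opposite one at $\bar\lambda$, and zero elsewhere. By \cite{Mumford}, \S21, it is an Albert algebra, and $D\otimes\QQ_\ell=\Lambda\times\Lambda^{\rm op}$.

Apply Thm.~\ref{main} with $k=\QQ$, the trivial action on $D$, and $\Omega=\{\ell\}$. On the $\lambda$-part of $M_\ell$, the semisimple group $\SU_D(M_B,\psi)$ has commutant $\Lambda$, so it acts irreducibly. Every open subgroup of $G_\QQ$ commutes with $\Lambda$, and its image contains a Zariski dense subgroup of this group.
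\end{proof}

\subsection{Trace fields of compatible systems.}
Let $E$ be a number field. An {\it $E$-rational compatible system} is a family of continuous representations $\rho_\sigma:G_\QQ\to{\rm GL}_N(\bar\QQ_\ell)$, indexed by all primes $\ell$ and all embeddings $\sigma:E\to\bar\QQ_\ell$, with the following property. For every prime $p$ outside a fixed finite set there is a polynomial $P_p\in E[X]$ such that, for $\ell\neq p$, the representation $\rho_\sigma$ is unramified at $p$ and the geometric Frobenius $\Frob_p$ has characteristic polynomial $\sigma(P_p)$. The system is {\it pure of weight $w\in\ZZ$} if the roots of $P_p$ have absolute value $p^{w/2}$ under every complex embedding. Let $a_p\in E$ be the sum of the roots of $P_p$. The {\it trace field} is the subfield of $E$ generated by the $a_p$.

In the next proposition the Galois image is large at all primes, and not only at finitely many given ones. The first step of the proof is Serre's argument for the independence of the rank.

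\begin{prop}\label{allprimes}
Let $E$ be a CM field. Let $M$ be given by Thm.~\ref{main} for $k=\QQ$, $D=E$ with the trivial action, and $\Omega=\{\ell_0\}$. Let $\rho_\sigma$ be the $\sigma$-part of $M_\ell(1)\otimes\bar\QQ_\ell$. Then the $\rho_\sigma$ form an $E$-rational compatible system which is pure of weight zero. For every $\ell$ and every $\sigma$, the Zariski closure $\cG_\sigma$ of the image of $\rho_\sigma$ has identity component $\SL_N$.
\end{prop}

\begin{proof}
Write $M=(Z,\pi)$ and let $p\neq\ell$ be a prime of good reduction of $Z$. For $a\in E$ and $m\geq1$, the Lefschetz formula expresses the trace of $a\Frob_p^m$ on $M_\ell$ as an intersection number on the reduction of $Z\times Z$. So this trace is rational and independent of $\ell$, and the same holds on $M_\ell(1)$. Hence there is a unique $a_{p,m}\in E$ with
$$\Tr\bigl(a\Frob_p^m\mid M_\ell(1)\bigr)=\Tr_{E/\QQ}(a\,a_{p,m})\quad\text{for all } a\in E.$$
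This means that $\Tr\rho_\sigma(\Frob_p^m)=\sigma(a_{p,m})$ for all $\sigma$, and Newton's identities give the polynomials $P_p$. Purity follows from the Weil conjectures.

The representations $\rho_\sigma$ are of Hodge--Tate type by \cite{Faltings}. A Hodge--Tate character of $G_\QQ$ is the product of a character of finite order and an integral power of the cyclotomic character, see \cite{Serre68}, Chap.~III. Since the weight is zero, the determinant of every subrepresentation of $\rho_\sigma$ has finite order. In particular $\cG_\sigma^0\subseteq\SL_N$. By Thm.~\ref{main}, equality holds for an embedding $\sigma_0$ into $\bar\QQ_{\ell_0}$.

Let $\sigma$ be arbitrary. The rank of $\cG_\sigma^0$ is the dimension of the Zariski closure of the set of characteristic polynomials of elements of $\cG_\sigma$. By Chebotarev's theorem, this is the dimension of the closure of the set of $P_p$ with $p\nmid\ell\ell_0$ in affine space over $E$. The same description applies to $\sigma_0$. So $\cG_\sigma^0$ contains a maximal torus of $\SL_N$. The determinant of this torus on a nonzero proper invariant subspace has infinite order. It follows that $\rho_\sigma$ is irreducible.

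The weights of the torus are distinct, so the restriction to $\cG^0_\sigma$ is a sum of pairwise non-isomorphic irreducible modules. They are permuted transitively by $\cG_\sigma$. If there is more than one, then some element fixes none of them, and the trace vanishes on its connected component. Then $a_p=0$ for a set of primes of positive density. On the other hand, the trace does not vanish identically on any coset of $\SL_N$. Its zero set in the compact $\ell_0$-adic Lie group $\rho_{\sigma_0}(G_\QQ)$ therefore has Haar measure zero, and the primes with $a_p=0$ have density zero, see \cite{Serre68}, I.2.2. This contradiction shows that $\cG^0_\sigma$ is irreducible. A connected irreducible subgroup of $\SL_N$ which contains a maximal torus is equal to $\SL_N$.
\end{proof}

\begin{thm}\label{traces}
For a number field $E_0$ the following conditions are equivalent:
\begin{enumerate}
\item The field $E_0$ is totally real or a CM field.
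\item There is a pure compatible system of representations of $G_\QQ$ with trace field $E_0$, all of whose members are Lie irreducible.
\end{enumerate}
If $E_0$ is a CM field, then such a system occurs in $H^2(Z)(1)$ for a smooth projective surface $Z$ over $\QQ$. If $E_0$ is totally real, then one occurs in $H^4(Z\times Z)(2)$.
\end{thm}

\begin{proof}
In a pure system, every root of $P_p$ generates a totally real field or a CM field. This class of fields is closed under taking composita and subfields. So the second condition implies the first.

Let $E$ be a CM field and let $(\rho_\sigma)$ be the system of Prop.~\ref{allprimes}. All its members are Lie irreducible. Suppose that two embeddings $\sigma,\tau:E\to\bar\QQ_{\ell_0}$ agree on all $a_p$. Then $\rho_\sigma\simeq\rho_\tau$ by Chebotarev's theorem. The commutant of $G_\QQ$ on $M_{\ell_0}$ is the commutative algebra $E\otimes\QQ_{\ell_0}$, so $\sigma=\tau$. Hence the trace field is $E$. This settles the case of CM fields.

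Let $E_0$ be totally real, and apply the above to $E=E_0(\sqrt{-1})$. For each embedding of $E_0$ into some $\bar\QQ_\ell$, choose an extension $\sigma$ to $E$, and consider the representation $\ad^0\rho_\sigma$ on the endomorphisms of trace zero. It is a direct summand of $\rho_\sigma\otimes\rho_{\bar\sigma}$, so it occurs in $H^4(Z\times Z)(2)$. It is Lie irreducible by Prop.~\ref{allprimes}. Complex conjugation replaces the roots of $P_p$ by their inverses. The Frobenius polynomials of the $\ad^0\rho_\sigma$ thus have coefficients in $E_0$, and we obtain an $E_0$-rational compatible system of weight zero.

Finally, let $\sigma,\tau:E\to\bar\QQ_{\ell_0}$ have different restrictions to $E_0$. By \eqref{su} and Thm.~\ref{main}, the Zariski closure of the image of $\rho_\sigma\oplus\rho_\tau$ contains $\SL_N\times\SL_N$. (The Tate twist does not affect the derived group.) So $\ad^0\rho_\sigma$ and $\ad^0\rho_\tau$ are not isomorphic, and as before the trace field is all of $E_0$.
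\end{proof}

\end{document}
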